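\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assume}{Assumption}

\newcommand{\ind}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LG}{\mathcal G}
\newcommand{\LA}{\mathcal A}
\newcommand{\LF}{\mathcal F}
\newcommand{\LT}{\mathcal T}
\newcommand{\n}{\mathbf n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{A perimeter law for the gauge-twisted critical Ising model in dimension three}
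\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We twist the Ising model on $\Z^3$ by a $\{-1,1\}$-valued gauge field whose flux is carried by a loop $\gamma$. The ratio of the twisted to the usual partition function is the probability that no FK cluster contains a cycle linking $\gamma$ an odd number of times. It is also the Wilson loop of the dual $\Z_2$ lattice gauge theory. We show that at the critical point this ratio lies between $e^{-C|\gamma|}$ and $e^{-c|\gamma|}$, whatever the shape of $\gamma$. Thus Wegner's gauge theory is deconfined at its critical coupling.

The main step is a crossing estimate valid at all scales: the critical FK-Ising model in a wired annulus of size $n$ has no crossing with probability at least $\exp(-Cn^{0.99})$. We assume neither the existence of critical exponents nor any strict inequality between them.
\end{abstract}

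\maketitle

\section{Introduction}

This article is about the free energy needed to twist the critical three-dimensional Ising model around a loop. We show that it is of the order of the length of the loop.

Let $|\cdot|$ be the sup norm, $\Lambda_n=\{x\in\Z^3: |x|\le n\}$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. Let $\gamma$ be a simple closed path with $|\gamma|$ edges in the dual lattice $(\Z+\frac12)^3$, and let $S$ be a finite set of dual plaquettes with boundary $\gamma$ modulo $2$. Define a gauge field $\sigma$ on the edges of $\Z^3$ by setting $\sigma(e)=-1$ if $e$ crosses $S$, and $\sigma(e)=1$ otherwise. The holonomy of a cycle, that is the product of $\sigma$ along it, is $-1$ exactly when its linking number with $\gamma$ is odd. For a box $\Lambda$, put
\[
Z_{\Lambda,\sigma}=\sum_{\zeta\in\{-1,1\}^\Lambda}\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma(x,y)\zeta_x\zeta_y\Big),
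\]
and let $Z_\Lambda$ be the same sum with $\sigma\equiv1$. Our object of study is
\begin{equation}\label{Eq W}
W_\beta(\gamma)=\lim_{\Lambda\uparrow\Z^3}\frac{Z_{\Lambda,\sigma}}{Z_\Lambda}.
\end{equation}
The limit exists, since the ratio is the expectation of a local function with free boundary conditions. It does not depend on $S$.

The quantity \eqref{Eq W} has two interpretations. The first is topological. Lupu \cite{Lu} proved that for the Gaussian free field (GFF) the analogous ratio is the probability that no sign cluster on the metric graph contains a cycle of holonomy $-1$. In Section 4 of that paper he records the Ising version, communicated by Lis, in which FK clusters replace sign clusters. For the GFF the ratio is given by determinants. For the Ising model in dimension three there is no formula, and one has to ask for its order of magnitude.

The second interpretation is Wegner's duality \cite{We}: $W_\beta(\gamma)$ is the expectation of the Wilson loop in the $\Z_2$ lattice gauge theory at the coupling $K$ given by $e^{-2K}=\tanh\beta$. Let $\beta_c$ be the critical point of the Ising model. For $\beta>\beta_c$ and rectangular loops, $-\log W_\beta(\gamma)$ is of the order of the enclosed area, by Lebowitz and Pfister \cite{LP}. For $\beta<\beta_c$ it is of the order of the perimeter; see Aizenman \cite{A25} and Duncan and Schweinhart \cite{DSch}, and \cite{ACCFR} for the earlier theory of random plaquettes. The proofs of the perimeter law use the exponential decay of correlations, so they give no constant that is uniform up to $\beta_c$. At $\beta_c$ the surface tension vanishes \cite{BLP,ADS}, which rules out an area law. To our knowledge, the order of $-\log W_{\beta_c}(\gamma)$ has remained open. We determine it.

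\begin{thmm}\label{Thm main}
There are constants $c,C>0$ such that for every simple closed dual path $\gamma$,
\[
e^{-C|\gamma|}\le W_{\beta_c}(\gamma)\le e^{-c|\gamma|}.
\]
The lower bound holds, with the same $C$, for all $\beta\le\beta_c$.
\end{thmm}

Combined with \cite{LP}, this shows that the perimeter law holds if and only if $\beta\le\beta_c$. The upper bound is elementary. The lower bound comes from an estimate on interfaces. Consider the critical Ising model on $\Lambda_{2n}\setminus\Lambda_n$. Let $Z_n^{++}$ be its partition function with plus boundary conditions, and $Z_n^{+-}$ the one with plus inside and minus outside. Set
\[
F_n=\log\big(Z_n^{++}/Z_n^{+-}\big).
\]
Then $e^{-F_n}$ is the probability that the critical FK-Ising model in the wired annulus has no open crossing.

\begin{thmm}\label{Thm interface}
There is $C>0$ such that $F_n\le Cn^{0.99}$ for every $n\ge1$.
\end{thmm}

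The point is that the exponent is smaller than $1$. About $|\gamma|/n$ annuli of size $n$ are needed to surround $\gamma$, so Theorem \ref{Thm main} follows once $F_n/n$ is summable over dyadic $n$. The trivial bound is $F_n\le Cn^2$. Let $\fm(n)$ be the critical magnetization at the center of $\Lambda_n$ with plus boundary conditions. The method of Bricmont, Lebowitz and Pfister \cite{BLP} bounds $F_n$ by $Cn^2\fm(cn)^2$. If the two-point function saturated the infrared bound, $\fm(n)^2$ would be at least of order $1/n$, and this method could not do better than $F_n\le Cn$. That is exactly the order at which the sum diverges.

We get past this threshold by a dichotomy. A correlation inequality (Proposition \ref{Prop three}) bounds the cost of deleting vertices from the annulus, and we disconnect the annulus in one of two ways.
\begin{itemize}
\item Suppose that the infrared bound is nearly saturated at some mesoscopic scale. Then a block of about that size is hardly more likely to be connected to the boundary than its center. We delete whole blocks.
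\item Suppose that it is not. Then there is a sparse set of vertices whose removal blocks almost all transmission of correlations. We delete this set first, after which a separating surface can be deleted cheaply.
\end{itemize}
Both cases use a saturation estimate (Proposition \ref{Prop saturation}). It says that when a weak field creates a magnetization somewhat larger than $n^{-1/2}$, a plus boundary condition at distance $n$ changes the magnetization by at most a constant factor.

Several ingredients have sources. Proposition \ref{Prop three} is a finite-difference form of the bound of \cite{BLP}, and is proved with the duplicated spins of Lebowitz \cite{Leb}. The sparse set is the boundary cluster of the folded current of \cite{ADTW,A25}. Duminil-Copin and Panis \cite{DP} used this set to bound the two-point function from below; here it serves as an obstacle. Comparing plus boundary conditions with a weak field is an idea of van Engelenburg, Garban, Panis and Severo \cite{EGPS}. The threshold $n^{-1/2}$ is suggested by the capacity estimates for the metric graph GFF \cite{LW,DPR}.

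The saturation estimate gives in particular $\fm(n)\le n^{-1/2+o(1)}$ (Proposition \ref{Prop one arm}), for which we claim no priority. Polynomial decay of $\fm(n)$, asked for in \cite{EGPS}, is the subject of the recent preprint \cite{P1}, and \cite{P2} treats scaling relations in dimension three. We use nothing from these works. A bound on $\fm(n)$ with an exponent strictly above $1/2$ at all scales would give another route to a bound $F_n\le Cn^{1-c}$; our dichotomy removes the need for one. We expect $F_n$ to be bounded, but we do not prove this.

The plan is the following. Section \ref{Sec prelim} lists the known facts that we use. Section \ref{Sec delete} bounds the cost of deleting vertices. Section \ref{Sec saturation} proves the saturation estimate and two consequences of it. In Section \ref{Sec proofs} we construct the sparse obstacle and prove both theorems. Section \ref{Sec interpret} discusses some implications.

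\section{Preliminaries}\label{Sec prelim}

We write $f\lesssim f'$ if $f\le Cf'$ for a constant $C$ that depends only on the parameters $\varepsilon$ and $C_0$ below, when these are present.

\subsection{Ferromagnets and correlation inequalities}

A \textit{ferromagnet} is a finite graph $\LG=(V,E)$ with couplings $J_{uv}\ge0$. We write $\la\cdot\ra_\LG$ for the expectation under the weights $\exp(\sum J_{uv}\zeta_u\zeta_v)$, and $\zeta_T=\prod_{u\in T}\zeta_u$. Subsets of $\Z^3$ carry the nearest-neighbor coupling $\beta_c$, unless otherwise stated. The ferromagnet $\LG\setminus A$ is obtained by deleting the vertices of $A$. To \textit{contract} a set is to identify its vertices, adding the couplings of parallel edges.

By the Griffiths inequalities, $\la\zeta_T\ra_\LG$ is non-negative and non-decreasing in the couplings. So it decreases under deletion and increases under contraction. Moreover,
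\begin{equation}\label{Eq neighbor}
\la\zeta_u\zeta_w\ra_\LG\ge\tanh(J_{uv})\la\zeta_v\zeta_w\ra_\LG .
\end{equation}
We use the Simon--Lieb inequality in the form given in \cite{DT}: if $x\in U\subset V$ and $y\notin U$, then
\begin{equation}\label{Eq SL}
\la\zeta_x\zeta_y\ra_\LG\le\sum_{v\in U,\ v'\notin U}\la\zeta_x\zeta_v\ra_U\,J_{vv'}\,\la\zeta_{v'}\zeta_y\ra_\LG .
\end{equation}

A non-negative magnetic field is encoded by a \textit{ghost} vertex $g$. We then write
\[
h_u=J_{ug},\qquad m(u)=\la\zeta_u\zeta_g\ra_\LG,\qquad \la\zeta_u;\zeta_v\ra_\LG=\la\zeta_u\zeta_v\ra_\LG-m(u)m(v).
\]
The GHS inequality \cite{GHS} states that the third cumulants of the spins are non-positive in such a field. It has the following standard consequences:
\begin{gather}
\la\zeta_u\zeta_v\zeta_w\zeta_g\ra_\LG\le m(u)\la\zeta_v\zeta_w\ra_\LG+m(v)\la\zeta_u\zeta_w\ra_\LG+m(w)\la\zeta_u\zeta_v\ra_\LG,\label{Eq GHS 3}\\
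\la\zeta_u;\zeta_v\ra_\LG\le\la\zeta_u\zeta_v\ra_{\LG\setminus g},\label{Eq GHS cov}\\
\sum_vh_v\la\zeta_u;\zeta_v\ra_\LG\le m(u)\le\sum_vh_v\la\zeta_u\zeta_v\ra_{\LG\setminus g},\label{Eq GHS lin}\\
\log\Big\la\exp\Big(\sum_uh_u\zeta_u\Big)\Big\ra_{\LG\setminus g}\le\frac12\sum_{u,v}h_uh_v\la\zeta_u\zeta_v\ra_{\LG\setminus g}.\label{Eq GHS exp}
\end{gather}

\subsection{The critical two-point function}

Let $G(x,y)$ be the two-point function on $\Z^3$ at $\beta_c$, and set
\[
\chi_k=\sum_{x\in\Lambda_k}G(0,x),\qquad \fz(k)=\chi_k/k^2 .
\]
The sliding-scale infrared bound \cite[Theorem 5.6]{AD} states that
\begin{equation}\label{Eq sliding}
\fz(k')\lesssim\fz(k)\qquad\text{for }k'\ge k\ge1 .
\end{equation}
By the Messager--Miracle-Sol\'e inequalities \cite{MMS}, $G(0,x)$ is non-increasing in the absolute value of each coordinate of $x$, and $G(0,x)\le G(0,y)$ when $|x|\ge3|y|$. Hence $G(0,x)\lesssim\chi_{|x|}/|x|^3$ for $x\ne 0$, and
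\begin{equation}\label{Eq IR}
G(0,x)\lesssim\frac{\fz(k)}{|x|}\lesssim\frac1{|x|}\qquad\text{for }|x|\ge k\ge1 .
\end{equation}
The magnetization of the infinite-volume plus state at $\beta_c$ in a uniform field $h$ is continuous on $[0,\infty)$, tends to $1$ as $h\to\infty$, and vanishes at $h=0$ \cite{ADS}.

\subsection{Random currents}

A \textit{current} $\n$ assigns a non-negative integer to each edge, and has weight $w(\n)=\prod_eJ_e^{\n(e)}/\n(e)!$. Its set of \textit{sources} $\partial\n$ consists of the vertices of odd total degree. If $Z^T$ is the total weight of the currents with $\partial\n=T$, then $\la\zeta_T\ra_\LG=Z^T/Z^\emptyset$. A \textit{sourceless current} on $\LG$ is a random current with law $w(\n)\ind_{\partial\n=\emptyset}/Z^\emptyset$. Connections in a current use the edges where it is positive.

We need two forms of the switching lemma \cite{A82,ADS,A25}. First, let $\mathcal D$ be a subgraph of $\LG$, and let $\n_1,\n_2$ be independent sourceless currents on $\mathcal D$ and on $\LG$. For a set $T$ of vertices of $\mathcal D$,
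\begin{equation}\label{Eq switch}
\PP\big(\text{each cluster of }(\n_1+\n_2)_{|\mathcal D}\text{ contains an even number of points of }T\big)=\la\zeta_T\ra_{\mathcal D}\la\zeta_T\ra_\LG .
\end{equation}
Second, for $x\neq y$, with both currents on $\LG$,
\begin{equation}\label{Eq trunc}
\la\zeta_x;\zeta_y\ra_\LG=\frac1{(Z^\emptyset)^2}\sum_{\partial\n_1=\{x,y\},\ \partial\n_2=\emptyset}w(\n_1)w(\n_2)\,\ind_{x\not\leftrightarrow g\text{ in }\n_1+\n_2}.
\end{equation}

We also use folded currents. Let $\Lambda$ be a box symmetric under the reflection $\theta$ in a lattice plane $H$, and let $\Lambda^-$ be the part of $\Lambda$ lying strictly on one side of $H$. Given a current on $\Lambda$, reflect its part on the other side and add it to its part on the side of $\Lambda^-$. Let $K\subset\Lambda^-$ be the set of vertices connected to $H$ in this sum. The switching principle for reflected currents \cite[Section 2.2]{DP} states that for $T\subset\Lambda^-$ and $x\in\Lambda^-$,
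\begin{equation}\label{Eq folded}
Z^T[x\in K]=Z^{T\triangle\{x,\theta x\}}[x\in K].
\end{equation}
Here the brackets restrict the sum to the event that they contain.

\subsection{Gauge fields and FK clusters}

Let $\phi_{\Lambda,\beta}$ be the FK-Ising measure with free boundary conditions and edge parameter $p=1-e^{-2\beta}$; see \cite{Gr}. It satisfies the FKG inequality and is stochastically increasing in $\beta$ and in the boundary conditions. Given all the other edges, an edge is open with probability between $p/(2-p)$ and $p$.

Let $\LT_\gamma$ be the decreasing event that no open cycle has holonomy $-1$. In the Edwards--Sokal expansion of $Z_{\Lambda,\sigma}$, a cluster has two admissible spin assignments if it contains no such cycle, and none otherwise. Therefore \cite[Section 4.2]{Lu},
\begin{equation}\label{Eq topo}
Z_{\Lambda,\sigma}/Z_\Lambda=\phi_{\Lambda,\beta}(\LT_\gamma).
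\end{equation}
The same expansion identifies $e^{-F_n}$ with the probability of no crossing of the wired annulus. By monotonicity, if $\beta\le\beta_c$ and $y+\Lambda_{2n+1}\subset\Lambda$, then
\begin{equation}\label{Eq no cross}
\phi_{\Lambda,\beta}\big(\text{no open path from $y+\Lambda_n$ leaves $y+\Lambda_{2n}$}\big)\ge e^{-F_n}.
\end{equation}

For $0\le\ell<r$, let $\LA(\ell,r)$ be the ferromagnet obtained from $\Z^3$ by contracting $\Lambda_\ell$ to a vertex $a$ and $\Z^3\setminus\Lambda_r$ to a vertex $b$. Put $\rho(\ell,r)=\la\zeta_a\zeta_b\ra_{\LA(\ell,r)}$. For any ferromagnet with two marked vertices $a,b$, put
\[
F(\LG)=2\artanh\la\zeta_a\zeta_b\ra_\LG .
\]
With this notation, $\fm(r)=\rho(0,r)$ and $F_n=F(\LA(n,2n))$.

\section{The cost of deleting vertices}\label{Sec delete}

\begin{prop}\label{Prop three}
Let $a,b,v$ be distinct vertices of a ferromagnet $\LG$. Then
\[
F(\LG)-F(\LG\setminus v)\le2\artanh\big(\la\zeta_a\zeta_v\ra_{\LG\setminus b}\,\la\zeta_v\zeta_b\ra_{\LG\setminus a}\big).
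\]
\end{prop}

\begin{proof}
The law of $(\zeta_a,\zeta_b,\zeta_v)$ is positive and invariant under the global spin flip. So it is proportional to $\exp(j_{ab}\zeta_a\zeta_b+j_{av}\zeta_a\zeta_v+j_{vb}\zeta_v\zeta_b)$ for unique real numbers $j_{ab},j_{av},j_{vb}$. Summing over $\zeta_v$ gives
\[
\artanh\la\zeta_a\zeta_b\ra_\LG=j_{ab}+\artanh(\tanh j_{av}\tanh j_{vb}).
\]
It is enough to show that
\begin{equation}\label{Eq jab}
0\le j_{ab}\le\artanh\la\zeta_a\zeta_b\ra_{\LG\setminus v},
\end{equation}
since the same bounds then hold for $j_{av}$ and $j_{vb}$ by permuting the three vertices.

Given $\zeta_v=1$, the other spins form an Ising model on $V'=V\setminus\{v\}$ in the field $h_u=J_{uv}\ge0$. Take two independent samples $\zeta,\zeta'$ of this model, let $T=\{u:\zeta_u\ne\zeta'_u\}$, and condition on $\{a,b\}\subset T$. The conditional odds of $\zeta_a=\zeta_b$ are $e^{4j_{ab}}$, so the conditional mean of $\zeta_a\zeta_b$ is $\tanh(2j_{ab})$.

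Let $\hat Z_T$ and $\la\cdot\ra_T^{\wedge}$ denote the partition function and expectation of the zero-field model on $T$ with couplings $2J$. Given $T$, the restriction of $\zeta$ to $T$ follows this model. The law of $T$ is proportional to
\[
\ind_{a,b\in T}\,\hat Z_T\,\hat Z_{V'\setminus T}\cdot\Big\la\exp\Big(2\sum_{u\in V'\setminus T}h_u\zeta_u\Big)\Big\ra^{\wedge}_{V'\setminus T}.
\]
Thus $\tanh(2j_{ab})$ is the average of $\la\zeta_a\zeta_b\ra_T^\wedge$ under this law, and in particular $j_{ab}\ge0$.

For $u\notin T$, the ratio $\hat Z_{T\cup\{u\}}/\hat Z_T=2\la\cosh(2\sum_{u'\in T}J_{uu'}\zeta_{u'})\ra_T^\wedge$ is increasing in $T$, by the Griffiths inequalities. So the weights $\hat Z_T\hat Z_{V'\setminus T}$ satisfy the FKG lattice condition. Again by the Griffiths inequalities, the last factor in the law of $T$ is decreasing in $T$, whereas $\la\zeta_a\zeta_b\ra_T^\wedge$ is increasing. By the FKG inequality, the average can only increase when $h$ is replaced by $0$. For $h=0$ it equals $\tanh(2\artanh\la\zeta_a\zeta_b\ra_{\LG\setminus v})$. This proves \eqref{Eq jab}.
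\end{proof}

\begin{cor}\label{Cor delete}
Let $U\subset V\setminus\{a,b\}$ be non-empty, and let $\LG'$ be obtained from $\LG$ by contracting $U$ to a vertex $v$. Suppose that $\la\zeta_a\zeta_v\ra_{\LG'\setminus b}\,\la\zeta_v\zeta_b\ra_{\LG'\setminus a}\le t\le1/2$. Then $F(\LG)-F(\LG\setminus U)\le4t$.
\end{cor}

\begin{proof}
We have $F(\LG)\le F(\LG')$ and $\LG'\setminus v=\LG\setminus U$. Apply Proposition \ref{Prop three} to $\LG'$, and use $\artanh t\le 2t$.
\end{proof}

\section{Saturation of the magnetization by a weak field}\label{Sec saturation}

Let $\LG$ be a ferromagnet with a ghost $g$, and let $A\subset V\setminus\{g\}$. Write $m_A$ for the magnetization in $\LG\setminus A$, extended by $0$ on $A$. Take independent sourceless currents $\n_1$ on $\LG\setminus A$ and $\n_2$ on $\LG$, and set
\[
\LF=\{\text{no vertex of $A$ is connected to $g$ in $\n_1+\n_2$}\},\qquad q(A)=\PP(\LF).
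\]

\subsection{A bound on the logarithmic derivative}

\begin{lemma}\label{Lem log der}
Let $x\ne g$ and $L\subset V\setminus\{x,g\}$. Then
\[
\sum_{y\in L}h_y\la\zeta_x;\zeta_y\ra_\LG\le m(x)\max_Aq(A),
\]
where $A$ ranges over the connected subsets of $\LG\setminus g$ that contain $x$ and meet $L$.
\end{lemma}

\begin{proof}
In \eqref{Eq trunc}, condition on the cluster $A$ of $x$ in $\n_1$. It contains $y$, and it does not contain $g$ if the indicator is non-zero. The restriction of $\n_1$ to $\LG\setminus A$ is then a sourceless current. Hence
\[
\la\zeta_x;\zeta_y\ra_\LG=\sum_{A\not\ni g}\pi_y(A)q(A),\qquad\pi_y(A)=Z^{\{x,y\}}[\text{the cluster of $x$ is $A$}]/Z^\emptyset .
\]
A current counted in $\pi_y(A)$ vanishes on the edge $yg$. Raising its value there to $1$ multiplies its weight by $h_y$ and changes its sources to $\{x,g\}$. This map is injective on pairs $(y,\n_1)$: in the new current, $y$ is the only vertex of the cluster of $x$ in $\LG\setminus g$ whose edge to $g$ is used. So $\sum_yh_y\sum_A\pi_y(A)\le m(x)$.
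\end{proof}

\subsection{Long paths are connected to the ghost}

Fix integers $n\ge2$ and $M\ge2n$, and real numbers $h>0$ and $0<\mu\le1$.

\begin{assume}\label{Assume}
The ferromagnet $\LG\setminus g$ contains $\Lambda_M$ with its nearest-neighbor couplings $\beta_c$. For all distinct $u,v\in\Lambda_M$,
\[
h_u\ge h,\qquad m(u)\ge\mu,\qquad\la\zeta_u\zeta_v\ra_{\LG\setminus g}\le C_0/|u-v| .
\]
\end{assume}

We call $A\subset V\setminus\{g\}$ \textit{crossing} if it contains a nearest-neighbor path from $\Lambda_n$ to $\partial\Lambda_{2n}$. We will show that $q(A)$ is small for such sets. The switching lemma gives a poor bound for the probability that two nearby points are both connected to $g$, but a good one for three points. The next lemma converts the latter into a moment bound.

\begin{lemma}\label{Lem triples}
For a set $\mathcal S$ of integers contained in an interval of $R$ integers, put
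\[
\Sigma(\mathcal S)=\sum_{i<j<k\text{ in }\mathcal S}\frac{\min(j-i,k-j)}{k-i}.
\]
For each integer $p\ge1$ there is $C_p$ such that $|\mathcal S|^3\le C_p\big(1+R^{1/p}\,\Sigma(\mathcal S)\big)$.
\end{lemma}

\begin{proof}
We may assume that $s=\lfloor|\mathcal S|/5^p\rfloor\ge2$. For $0\le l\le p$, let $d_l$ be the smallest diameter of a set of $5^ls$ points of $\mathcal S$. Since $1\le d_0$ and $d_p\le R$, there is $l<p$ with $d_{l+1}\le R^{1/p}d_l$. Take $5^{l+1}s$ points of diameter $d_{l+1}$, and split them into five consecutive groups of equal size. If $i,j,k$ lie in the first, third and fifth groups, then $\min(j-i,k-j)\ge d_l$ and $k-i\le d_{l+1}$. So $\Sigma(\mathcal S)\ge s^3R^{-1/p}$.
\end{proof}

\begin{lemma}\label{Lem hit}
Under Assumption \ref{Assume}, for every $\varepsilon>0$ and every crossing set $A$,
\begin{equation}\label{Eq hit}
q(A)\lesssim\frac{n^{\varepsilon}}{\mu^2n}+\frac1{h\mu M^2n}.
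\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\mu^2n\ge1$. We will use twice the following consequence of Jensen's inequality. If $X\ge0$ has positive mean and $\E[X\,|\,\LF]\le\frac12\E[X]$, then
\begin{equation}\label{Eq Cheb}
q(A)\le4\Var(X)/\E[X]^2 .
\end{equation}

Let $\mathcal C$ be the set of vertices connected to $A$ in $\n_1+\n_2$. Given $\mathcal C$, on the event $\LF$, both currents vanish on the edges leaving $\mathcal C$, and their restrictions to $\LG\setminus\mathcal C$ are independent sourceless currents. Since $m_{\mathcal C}\le m_A$, and by \eqref{Eq switch}, we get for $u\in\Lambda_M$
\begin{equation}\label{Eq cond}
\E[\n_2(ug)\,|\,\LF]\le h_um_A(u),\qquad\PP(u\leftrightarrow g\,|\,\LF)\le m_A(u)^2 .
\end{equation}

Up to a permutation and a change of sign of the coordinates, $A$ meets each of the squares $P_j=\{u\in\Lambda_M:u_3=j\}$ with $n<j\le2n$. Put $f=m_A/m\in[0,1]$ and $c_0=\frac12\tanh^2\beta_c$. Call $j$ \textit{screened} if $f<c_0$ on all of $P_j$.

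\medskip\noindent\textit{Case 1: at least $n/2$ indices are screened.}
Let $U$ be the union of the corresponding squares, and let $X=\sum_{u\in U}\n_2(ug)$. Differentiating $Z^\emptyset$ in the fields gives
\[
\E[X]=\sum_{u\in U}h_um(u)\ge\tfrac12h\mu M^2n,\qquad\Var(X)=\E[X]+\sum_{u,v\in U}h_uh_v\la\zeta_u;\zeta_v\ra_\LG .
\]
By \eqref{Eq GHS lin}, $\Var(X)\le2\E[X]$. By \eqref{Eq cond}, $\E[X\,|\,\LF]\le\frac12\E[X]$. So \eqref{Eq Cheb} gives the second term of \eqref{Eq hit}.

\medskip\noindent\textit{Case 2: at least $n/2$ indices are not screened.}
From now on $i,j,k$ range over these indices.

\smallskip\noindent\textit{Step 1: the test variables.}
Follow a nearest-neighbor path in $P_j$ from a point of $A$ to a point where $f\ge c_0$. Let $z_j$ be the first point of the path with $f(z_j)\ge c_0$, and $z_j'$ the preceding one. If $z_j'\notin A$, we call $j$ of \textit{type 1}. In that case \eqref{Eq neighbor}, applied in $\LG\setminus A$ and in $\LG$, gives
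\[
f(z_j)\le f(z_j')/\tanh^2\beta_c\le1/2 .
\]
If $z_j'\in A$, we call $j$ of \textit{type 2}.

Let $I_j$ be the indicator that $z_j$ is connected to $g$ in the restriction of $\n_1+\n_2$ to $\LG\setminus A$. By \eqref{Eq switch}, $\E[I_j]=f(z_j)m(z_j)^2$.

We thin these indicators. Let $p_0=1-1/\cosh\beta_c$. Given the parities of $\n_2$, its values are independent, and an even edge of coupling $\beta_c$ is non-zero with probability $p_0$. For $j$ of type 2, let $\eta_j=\ind_{\n_2(z_jz_j')>0}$ if $\n_2(z_jz'_j)$ is even, and let $\eta_j$ be a new independent Bernoulli$(p_0)$ variable if it is odd. For $j$ of type 1, let $\eta_j$ be a new independent Bernoulli$(p_0)$ variable. The type 2 edges are distinct and do not belong to $\LG\setminus A$. Therefore the $\eta_j$ are i.i.d.\ and independent of the family $(I_j)$. Take further independent Bernoulli variables $\eta_j'$ of means $\mu^2/m(z_j)^2$, and set
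\[
Y_j=\eta_j\eta'_jI_j,\qquad X=\sum_jY_j .
\]
Then $\E[Y_j]=p_0\mu^2f(z_j)$, so that $\E[X]\gtrsim\mu^2n$.

If $j$ is of type 2 and $Y_j=1$, then $A$ is connected to $g$ through the edge $z_jz_j'$. Hence $Y_j=0$ on $\LF$. If $j$ is of type 1, then \eqref{Eq cond} gives $\E[Y_j\,|\,\LF]\le p_0\mu^2f(z_j)^2\le\frac12\E[Y_j]$. So $\E[X\,|\,\LF]\le\frac12\E[X]$. By \eqref{Eq Cheb}, it remains to show that
\begin{equation}\label{Eq var goal}
\Var(X)\lesssim\mu^2n^{1+\varepsilon}.
\end{equation}

\smallskip\noindent\textit{Step 2: distant pairs.}
Let $R=\lceil\mu^{-2}\rceil$, so that $R\le n$ and $\mu^2R\le2$. For $i\ne j$, put $\delta_{ij}=C_0/(\mu^2|i-j|)$. Note that $|z_i-z_j|\ge|i-j|$. By \eqref{Eq GHS cov} and Assumption \ref{Assume},
\begin{equation}\label{Eq two pt}
\la\zeta_{z_i}\zeta_{z_j}\ra_\LG\le m(z_i)m(z_j)(1+\delta_{ij}),\qquad
\la\zeta_{z_i}\zeta_{z_j}\ra_{\LG\setminus A}\le m(z_i)m(z_j)\big(f(z_i)f(z_j)+\delta_{ij}\big).
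\end{equation}
If $I_iI_j=1$, then $z_i$ and $z_j$ are connected in $\LG\setminus A$. By \eqref{Eq switch}, $\E[I_iI_j]$ is at most the product of the two quantities in \eqref{Eq two pt}. Hence
\begin{equation}\label{Eq far}
\Cov(Y_i,Y_j)\le\mu^4(2\delta_{ij}+\delta_{ij}^2)\lesssim\frac{\mu^2}{|i-j|}\qquad\text{when }|i-j|\ge R .
\end{equation}

\smallskip\noindent\textit{Step 3: close pairs.}
Let $B$ be an interval of $R$ integers. Take $i<j<k$ in $B$, and let $d=\min(j-i,k-j)$. Apply \eqref{Eq switch} with $T=\{z_i,z_j,z_k,g\}$, and then \eqref{Eq GHS 3} and \eqref{Eq two pt}. This gives
\[
\E[I_iI_jI_k]\le\la\zeta_T\ra_\LG^2\le9\,m(z_i)^2m(z_j)^2m(z_k)^2\Big(1+\frac{C_0}{\mu^2d}\Big)^2 .
\]
Since $\mu^2d\le2$, it follows that $\E[Y_iY_jY_k]\lesssim\mu^2/d^2$. So the set $\mathcal S_B=\{j\in B:Y_j=1\}$ satisfies
\[
\E[\Sigma(\mathcal S_B)]\lesssim\mu^2R\sum_{1\le s,t\le R}\frac1{\min(s,t)(s+t)}\lesssim\log^2(2R).
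\]
Lemma \ref{Lem triples}, with $p>1/\varepsilon$, yields $\E[|\mathcal S_B|^2]\le\E[|\mathcal S_B|^3]\lesssim n^\varepsilon$.

Cover $(n,2n]$ by at most $2n/R\le 2\mu^2n$ consecutive intervals $B$. Two indices with $|i-j|<R$ lie in the same interval or in adjacent ones. So their total contribution to $\Var(X)$, including the diagonal, is at most
\[
3\sum_B\E[|\mathcal S_B|^2]\lesssim\mu^2n^{1+\varepsilon}.
\]
By \eqref{Eq far}, the contribution of the other pairs is $\lesssim\mu^2n\log n$. This proves \eqref{Eq var goal}.
\end{proof}

\begin{prop}\label{Prop saturation}
Suppose that Assumption \ref{Assume} holds, and that for some $\varepsilon>0$ the right-hand side of \eqref{Eq hit} is at most $1/\log n$. Let $x\ne g$ and $L\subset\Lambda_M\setminus\{x\}$ be such that every connected subset of $\LG\setminus g$ that contains $x$ and meets $L$ is crossing. Let $m^\lambda(x)$ be the magnetization at $x$ after a field $\lambda$ has been added at each point of $L$. Then
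\[
m^{3\beta_c}(x)\lesssim m^{\lambda_0}(x),\qquad\text{where }\lambda_0=n^{-3}.
\]
\end{prop}

\begin{proof}
Adding a non-negative field preserves Assumption \ref{Assume}, and makes $h_y\ge\lambda$ on $L$. By Lemmas \ref{Lem log der} and \ref{Lem hit},
\[
\lambda\frac{d}{d\lambda}\log m^\lambda(x)\lesssim\frac1{\log n}.
\]
Integrate from $\lambda_0$ to $3\beta_c$. If $\lambda_0>3\beta_c$, the claim follows from monotonicity.
\end{proof}

\subsection{Connecting a point or a block to the boundary}

From here on we fix $\varepsilon=10^{-5}$.

\begin{prop}\label{Prop one arm}
For $r\ge1$, we have $\fm(r)\lesssim r^{-1/2+\varepsilon}$.
\end{prop}

\begin{proof}
By monotonicity, we may take $r=2n$ with $n$ large. Let $\mu=n^{-1/2+\varepsilon}$, and choose $h>0$ such that the critical infinite-volume magnetization in the field $h$ equals $\mu$. Let $\LG$ be $\Lambda_M$ with the field $h$ and with plus boundary conditions, encoded as additional fields on $\partial\Lambda_M$. Assumption \ref{Assume} holds, by the Griffiths inequalities and \eqref{Eq IR}. The first term of \eqref{Eq hit} equals $n^{-\varepsilon}$, and the second tends to $0$ as $M\to\infty$. So for large $M$, Proposition \ref{Prop saturation} applies with $x=0$ and $L=\partial\Lambda_{2n}$.

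Plus boundary conditions for $\Lambda_{2n}$ amount to fields of at most $3\beta_c$ on $L$. Therefore
\[
\fm(2n)\le m^{3\beta_c}(0)\lesssim m^{\lambda_0}(0)\le m(0)+n^{-3}|L| .
\]
As $M\to\infty$, the right-hand side tends to $\mu+O(1/n)$.
\end{proof}

The proof works for every $\varepsilon\in(0,1/2)$. The next proposition treats a block, when the infrared bound is nearly saturated at a slightly smaller scale.

\begin{prop}\label{Prop block}
Let $k$ be a sufficiently large integer such that $\fz(k)\ge k^{-1/6}$, and let $\ell=\lceil k^{7/6+\varepsilon}\rceil$. For every integer $r\ge k^{7/3}$,
\[
\rho(\ell-1,r)\lesssim k^{13/12+3\varepsilon}\,r^{-1/2+\varepsilon}.
\]
\end{prop}

\begin{proof}
Let $h=(k^3\chi_k)^{-1/2}$. Then $\ell^{-3}\lesssim h\le k^{-29/12}$. Let $\LG$ be obtained from $\Z^3$ by contracting the complement of $\Lambda_r$ to a vertex $b$, whose spin is not fixed, and putting the field $h$ on $\Lambda_{3\ell}$. We check Assumption \ref{Assume} with $n=\ell$ and $M=2\ell$.

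Since $\ell\lesssim r^{1/2+\varepsilon}$, Proposition \ref{Prop one arm} gives, for $u\in\Lambda_{3\ell}$,
\begin{equation}\label{Eq ub}
\la\zeta_u\zeta_b\ra_{\LG\setminus g}\le\fm(r-3\ell)\lesssim r^{-1/2+\varepsilon}.
\end{equation}
Apply \eqref{Eq GHS cov} in $\LG\setminus g$, with $b$ in the role of the ghost. For distinct $u,v\in\Lambda_{2\ell}$ we obtain
\[
\la\zeta_u\zeta_v\ra_{\LG\setminus g}\le G(u,v)+\fm(r-3\ell)^2\lesssim1/|u-v| .
\]

Next, let $u\in\Lambda_{2\ell}$ and $Q=\sum_{v\in u+\Lambda_k}\zeta_v$, and let $\la\cdot\ra$ denote the critical state on $\Z^3$. By \eqref{Eq sliding}, $\la Q^2\ra\le|\Lambda_k|\chi_{2k}\lesssim h^{-2}$. By the Griffiths inequalities and \eqref{Eq GHS exp},
\[
m(u)\ge\frac{\la\zeta_ue^{hQ}\ra}{\la e^{hQ}\ra}\ge h\chi_k\,e^{-h^2\la Q^2\ra/2}\ge c\,(\chi_k/k^3)^{1/2}=:\mu,
\]
for an absolute constant $c>0$. So Assumption \ref{Assume} holds with an absolute constant $C_0$. Moreover,
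\[
\mu^2\ell=c^2\,\fz(k)\,\ell/k\gtrsim k^\varepsilon,\qquad h\mu\ell^3=c\,(\ell/k)^3\gtrsim k^{1/2}.
\]
Hence the right-hand side of \eqref{Eq hit}, with $\varepsilon/10$ in place of $\varepsilon$, is at most $1/\log\ell$ when $k$ is large. Proposition \ref{Prop saturation} applies with $x=b$ and $L=\partial\Lambda_\ell$.

Viewing the vertex $a$ of $\LA(\ell-1,r)$ as a ghost, we see that $\rho(\ell-1,r)$ is the magnetization of $b$ when $\Lambda_{\ell-1}$ is deleted and fields of at most $\beta_c$ are put on $L$. By the Griffiths inequalities, \eqref{Eq GHS lin} and \eqref{Eq ub},
\[
\rho(\ell-1,r)\le m^{3\beta_c}(b)\lesssim m^{\lambda_0}(b)\le\sum_{u\in\Lambda_{3\ell}}(h+\ell^{-3})\la\zeta_u\zeta_b\ra_{\LG\setminus g}\lesssim h\ell^3r^{-1/2+\varepsilon}.
\]
Finally, $h\ell^3\lesssim k^{-29/12+7/2+3\varepsilon}=k^{13/12+3\varepsilon}$.
\end{proof}

\section{Interface free energy and the perimeter law}\label{Sec proofs}

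\subsection{A sparse obstacle}

When $\fz$ is small, the transmission of correlations out of a box can be blocked by deleting far fewer vertices than a separating surface contains.

\begin{lemma}\label{Lem obstacle}
Let $r\ge2$, $1\le k\le k'\le r$ and $\Gamma\subset\Lambda_r$. There are an integer $s\in[2r,4r)$ and a set $K\subset\Lambda_s$ such that
\[
|K|\lesssim r^2\,\fz(k)\log r,\qquad\sum_{x\in\Gamma\setminus K}\ \sum_{v\in\partial\Lambda_s\setminus K}\la\zeta_x\zeta_v\ra_{\Lambda_s\setminus K}\lesssim|\Gamma|\,k\,\fz(k') .
\]
\end{lemma}

\begin{proof}
In this proof a correlation is understood to be $0$ if one of its points has been deleted. Fix $s\in[2r,4r)$, and let $\theta$ be the reflection in the plane $H=\{x_3=s+k\}$. Take a large box $\Lambda\supset\Lambda_s$ symmetric under $\theta$, and let $\Lambda^-$ be its part below $H$. Let $K_1$ be the set defined before \eqref{Eq folded}, for a sourceless current on $\Lambda$.

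If $\theta x$ is the only source above $H$, then it is connected to $H$, and so $x\in K_1$. Thus \eqref{Eq folded}, with $T=\emptyset$ and with $T=\{x,v\}$, gives for distinct $x,v\in\Lambda^-$
\[
\PP(x\in K_1)=\la\zeta_x\zeta_{\theta x}\ra_\Lambda,\qquad Z^{\{x,v\}}[x\notin K_1]/Z^\emptyset=\la\zeta_x\zeta_v\ra_\Lambda-\la\zeta_x\zeta_{\theta v}\ra_\Lambda .
\]
If the sources are $\{x,v\}$ and $x\notin K_1$, then $v\notin K_1$ as well. Given $K_1$, the current vanishes on the edges leaving $\Lambda^-\setminus K_1$, and it is constrained inside this set only through its sources. So the second quantity equals $\E[\la\zeta_x\zeta_v\ra_{\Lambda^-\setminus K_1}]$, which is at least $\E[\la\zeta_x\zeta_v\ra_{\Lambda_s\setminus K_1}]$.

Let $\Lambda\uparrow\Z^3$ along a subsequence for which the law of $K_1\cap\Lambda_s$ converges. We obtain a random subset of $\Lambda_s$, still denoted by $K_1$, such that for distinct $x,v\in\Lambda_s$
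\begin{equation}\label{Eq K1}
\PP(x\in K_1)=G(x,\theta x),\qquad\E\big[\la\zeta_x\zeta_v\ra_{\Lambda_s\setminus K_1}\big]\le G(x,v)-G(x,\theta v).
\end{equation}
By \eqref{Eq IR},
\[
\E[|K_1|]\lesssim r^2\sum_{j=k}^{2s+k}\frac{\fz(k)}j\lesssim r^2\,\fz(k)\log r .
\]

Now choose $s$ uniformly among the integers of $[2r,4r)$, and fix $x\in\Lambda_r$. On the top face of $\Lambda_s$ we have $\theta v=v+2ke_3$. The differences $G(x,v)-G(x,v+2ke_3)$ are non-negative when $v_3\ge x_3$. So by \eqref{Eq K1},
\[
\E\Big[\sum_{v\in\Lambda_s,\ v_3=s}\la\zeta_x\zeta_v\ra_{\Lambda_s\setminus K_1}\Big]\le\frac1{2r}\sum_{v\in[-4r,4r]^2\times[2r,4r)}\big(G(x,v)-G(x,v+2ke_3)\big).
\]
In each of the $(8r+1)^2$ vertical columns the sum telescopes, leaving at most $2k$ positive terms. In each of these terms $|v-x|\ge r\ge k'$, so each is $\lesssim\fz(k')/r$ by \eqref{Eq IR}. The expectation is therefore $\lesssim k\,\fz(k')$.

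For the same $s$, construct sets $K_2,\dots,K_6$ in the same way for the other five faces, and let $K$ be the union of the six sets. By the Griffiths inequalities, both bounds of the lemma hold in expectation. By Markov's inequality they hold simultaneously, with larger constants, for some realization of $(s,K)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm interface}}

We may assume that $n$ is large. Let
\[
\LA=\LA(n,2n),\qquad\Gamma=\partial\Lambda_{\lfloor3n/2\rfloor},\qquad r=\lfloor n/20\rfloor .
\]
We delete vertices of $\LA$ in successive steps until all of $\Gamma$ has been removed. At that point $a$ and $b$ are disconnected, so $F=0$. Hence $F_n$ is the sum of the decrements of $F$, which we bound by Corollary \ref{Cor delete}.

Let $\LG$ be the graph at any stage. If $v$ is within distance $4r$ of $\Gamma$, then $v+\Lambda_r\subset\Lambda_{2n}\setminus\Lambda_n$. Restoring the deleted vertices and contracting the complement of $v+\Lambda_r$ shows that
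\begin{equation}\label{Eq single}
\la\zeta_v\zeta_a\ra_{\LG}\le\fm(r),\qquad\la\zeta_v\zeta_b\ra_{\LG}\le\fm(r).
\end{equation}
In the same way, if $y\in\Gamma$ and a subset of $y+\Lambda_{\ell-1}$ is contracted to a vertex $v$, with $\ell\le r$, then both correlations are at most $\rho(\ell-1,r)$.

Set
\[
k_1=\lceil r^{3/49}\rceil,\qquad k_2=\lfloor r^{3/7}\rfloor .
\]

\medskip\noindent\textit{Case 1: $\fz(k)\ge k^{-1/6}$ for some $k\in\{k_1,k_2\}$.}
Let $\ell=\lceil k^{7/6+\varepsilon}\rceil$ and $\rho=\rho(\ell-1,r)$. By Proposition \ref{Prop block}, and since $k\le r^{3/7}$,
\[
\rho\lesssim k^{13/12+3\varepsilon}r^{-1/2+\varepsilon}\le r^{-1/28+3\varepsilon}.
\]
In particular $\rho\le1/2$. Cover $\Gamma$ by $O(r^2/\ell^2)$ cubes $y+\Lambda_{\ell-1}$ with $y\in\Gamma$, and delete what remains of these cubes one after another. Each step costs at most $4\rho^2$. Therefore
\[
F_n\lesssim\frac{r^2}{\ell^2}\,\rho^2\lesssim r^{1+2\varepsilon}k^{-1/6+4\varepsilon}\le r^{1-1/98+4\varepsilon}.
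\]

\medskip\noindent\textit{Case 2: $\fz(k_1)<k_1^{-1/6}$ and $\fz(k_2)<k_2^{-1/6}$.}
Cover $\Gamma$ by a bounded number of cubes $y+\Lambda_r$ with $y\in\Gamma$, and treat them one after another. For a given $y$, let $\Gamma_y=\Gamma\cap(y+\Lambda_r)$, so that $|\Gamma_y|\lesssim r^2$. Apply Lemma \ref{Lem obstacle}, translated by $y$, to $\Gamma_y$ with $k=k_1$ and $k'=k_2$. It provides a cube $\Delta=y+\Lambda_s$ with $s<4r$, and a set $K\subset\Delta$.

First delete the remaining vertices of $K$, one by one. By \eqref{Eq single}, the total cost is at most $4|K|\,\fm(r)^2$.

Then delete the remaining vertices $x$ of $\Gamma_y$, one by one. Put
\[
t(x)=\sum_{v\in(y+\partial\Lambda_s)\setminus K}\la\zeta_x\zeta_v\ra_{\Delta\setminus K}.
\]
Apply \eqref{Eq SL} in the current graph $\LG$, taking for $U$ the set of remaining vertices of $\Delta$, which is contained in $\Delta\setminus K$. Each vertex of $\Delta$ has at most three neighbors outside $\Delta$, and these satisfy \eqref{Eq single}. Hence
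\[
\la\zeta_x\zeta_a\ra_\LG\le3\beta_c\,t(x)\,\fm(r).
\]
Combined with \eqref{Eq single}, this shows that deleting $x$ costs at most $12\beta_c\,t(x)\,\fm(r)^2$. The smallness condition in Corollary \ref{Cor delete} is met because the product of the two correlations is also at most $\fm(r)^2\le1/2$.

Summing these costs, and using Lemma \ref{Lem obstacle} and Proposition \ref{Prop one arm}, we find
\[
F_n\lesssim r^2\,\fm(r)^2\big(\fz(k_1)\log r+k_1\fz(k_2)\big)\lesssim r^{1+2\varepsilon}\big(r^{-1/98}\log r+r^{3/49-1/14}\big)\lesssim r^{1-1/98+4\varepsilon}.
\]

In both cases the exponent $1-1/98+4\varepsilon$ is smaller than $0.99$. \qed

\subsection{Proof of Theorem \ref{Thm main}}

We start with the lower bound. Let $\beta\le\beta_c$, and let $d(x)$ be the distance from $x$ to the curve $\gamma$. For $n\in\{1,2,4,\dots\}$ with $n\le|\gamma|$, set
\[
\mathcal Y_n=\{y\in n\Z^3:4n\le d(y)\le11n\}.
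\]
The curve $\gamma$ can be covered by $O(|\gamma|/n)$ cubes of side $n$, so $|\mathcal Y_n|\lesssim|\gamma|/n$. Let $\mathcal E$ be the intersection of the following decreasing events.
\begin{enumerate}
\item Every edge with an endpoint $x$ such that $d(x)<5$ is closed.
\item For every such $n$ and every $y\in\mathcal Y_n$, no open path from $y+\Lambda_n$ leaves $y+\Lambda_{2n}$.
\end{enumerate}

We claim that $\mathcal E\subset\LT_\gamma$. Suppose that $\mathcal E$ occurs and that some open cycle has holonomy $-1$. We may choose the surface $S$ inside the smallest rectangular box containing $\gamma$. The cycle crosses $S$, so it has a vertex $x$ with $d(x)\le|\gamma|$. By (1), $d(x)\ge5$. Let $n$ be the power of $2$ with $5n\le d(x)<10n$, and choose $y\in n\Z^3$ with $|x-y|\le n$. Then $y\in\mathcal Y_n$. By (2), the cycle stays in $y+\Lambda_{2n}$. But the convex hull of this cube is disjoint from $\gamma$, so the cycle does not link $\gamma$. This contradiction proves the claim.

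The event (1) involves $O(|\gamma|)$ edges, each of which is closed with conditional probability at least $e^{-2\beta_c}$. For all large $\Lambda$, the FKG inequality, \eqref{Eq no cross} and Theorem \ref{Thm interface} give
\[
-\log\phi_{\Lambda,\beta}(\LT_\gamma)\lesssim|\gamma|+\sum_{j\ge0}\frac{|\gamma|}{2^j}\,2^{0.99j}\lesssim|\gamma| .
\]
The lower bound now follows from \eqref{Eq topo}.

For the upper bound, note that each edge of $\gamma$ pierces a plaquette of $\Z^3$ whose boundary has holonomy $-1$. A plaquette shares an edge with $12$ others, so at least $|\gamma|/13$ of these plaquettes can be chosen edge-disjoint. On $\LT_\gamma$, none of them is entirely open. With $p=1-e^{-2\beta_c}$, we conclude that
\[
W_{\beta_c}(\gamma)\le\Big(1-\Big(\frac p{2-p}\Big)^4\Big)^{|\gamma|/13}.\tag*{\qed}
\]

\section{Interpretations and implications}\label{Sec interpret}

\subsection{Static charges at the critical coupling}

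Let $\gamma_{R,T}$ be a rectangular loop with sides $R$ and $T$. The potential between two static charges at distance $R$ in the gauge theory is
\[
V_\beta(R)=\limsup_{T\to\infty}-\frac1T\log W_\beta(\gamma_{R,T}).
\]
It grows linearly in $R$ when $\beta>\beta_c$ \cite{LP}. Theorem \ref{Thm main} gives the following.

\begin{cor}
We have $\sup_{\beta\le\beta_c}\sup_{R\ge1}V_\beta(R)<\infty$.
\end{cor}

So an isolated charge has finite energy at the critical coupling, and this energy stays bounded as the transition is approached from the deconfined side. In particular there is no logarithmic confinement at the transition. The borderline estimate $F_n\le Cn$ would not have excluded this.

\subsection{The influence of boundary conditions}

Theorem \ref{Thm interface} also controls arbitrary boundary conditions, including those that force many interfaces.

\begin{cor}
Let $\beta\le\beta_c$, and let $\PP^\xi$ be the Ising measure on $\Lambda_{2n}$ with boundary spins $\xi$. For all $\xi,\xi'$ and every event $\mathcal B$ depending only on the spins in $\Lambda_n$,
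\[
\PP^\xi(\mathcal B)\le\exp(Cn^{0.99})\,\PP^{\xi'}(\mathcal B).
\]
\end{cor}

\begin{proof}
Let $u(\eta,\xi)$ be the logarithm of the partition function of the annulus, with spins $\eta$ on $\Lambda_n$ and $\xi$ outside $\Lambda_{2n}$. By the FKG inequality, the increments of $u$ in one variable are non-decreasing in the other. So $\eta\mapsto u(\eta,+)-u(\eta,\xi)$ is non-decreasing, and its oscillation is at most
\[
u(+,+)-u(+,-)-u(-,+)+u(-,-).
\]
This is at most $2F_n$, by the Griffiths inequalities. Hence on $\Lambda_n$ the density of $\PP^\xi$ with respect to $\PP^+$ lies between $e^{-2F_n}$ and $e^{2F_n}$.
\end{proof}

\subsection{Comparison with the free field}

For the GFF, the formula of \cite{Lu} expresses the twisted free energy as the mass of the random walk loops of holonomy $-1$. In dimension three, each box near $\gamma$ contributes a bounded amount through the loops of its own size. Theorem \ref{Thm main} shows that the topological probability of the critical Ising model has the same exponential order, although no determinant is available. For a single scale our bound is $n^{0.99}$ rather than a constant, and we have not tried to optimize the exponent. Showing that $F_n$ is bounded would give a box-crossing property for the critical FK-Ising model in dimension three. We leave this open.

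\end{document}
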